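# Singular integrals and uniform rectifiability in Carnot groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fässler and Orponen proved that smooth odd or horizontally odd kernels define bounded singular integrals on regular curves in the first Heisenberg group. We extend this to uniformly rectifiable sets of any dimension in any Carnot group, assuming oddness only on the first layer. The odd part of the kernel need only be Lipschitz and the even part $C^{1,1}$, and both requirements are sharp. Conversely, boundedness of these operators characterises uniform rectifiability. In particular, a smooth homogeneous kernel that is bounded on horizontal lines is bounded on all regular curves. This answers a question of Fässler and Orponen.

## 1. Introduction

### 1.1. Setting

Let $G$ be a Carnot group, identified by the exponential map with its Lie algebra $\mathfrak g=V_1\oplus\dots\oplus V_s$. Euclidean spaces are included. Then $p^{-1}=-p$, and the projection $\pi:G\to V_1$ is a homomorphism. Let $\delta_r$ be the dilations, $|\cdot|$ a Euclidean norm, and $d(p,q)=\|p^{-1}q\|$ a homogeneous metric. On bounded sets,
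$$|p|\lesssim\|p\|,\qquad |p-\pi p|\lesssim\|p\|^2.\tag{1}$$
Balls are closed. Fix an integer $m\ge1$. A *horizontal $m$-plane* is an $m$-dimensional abelian subspace of $V_1$.

A closed set $\Gamma\subset G$ of positive diameter is *$m$-regular* if $\mu=\mathcal H^m|_\Gamma$ satisfies $\mu(B(p,r))\approx r^m$ for $p\in\Gamma$ and $0<r\le\operatorname{diam}\Gamma$. It is *uniformly rectifiable* (UR) if, in addition, there are $L,c>0$ such that for each such ball there is an $L$-Lipschitz map
$$f:E\to\Gamma\cap B(p,r),\qquad E\subset B_{\mathbb R^m}(0,r),\qquad \mu(f(E))\ge cr^m.\tag{2}$$
A *regular curve* is a $1$-regular Lipschitz image of a closed interval. Regular curves are UR: parametrise with constant speed a simple arc in $\Gamma\cap B(p,r/3)$ from $p$ to a point at distance $r/3$.

Let $k:G\setminus\{0\}\to\mathbb R$. (For complex kernels, take real and imaginary parts.) Put
$$k_r=r^m\,k\circ\delta_r,\qquad k^\pm(p)=\tfrac12\big(k(p)\pm k(-p)\big).$$
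Write $k\in\mathcal K^{0,1}$, $\mathcal K^{1,1}$ or $\mathcal K^\infty$ if $\{k_r\}_{r>0}$ is bounded in the Euclidean space $C^{0,1}_{\rm loc}$, $C^{1,1}_{\rm loc}$ or $C^\infty_{\rm loc}$ of $G\setminus\{0\}$, respectively. Define
$$T_\varepsilon g(p)=\int_{d(p,q)>\varepsilon}k(p^{-1}q)g(q)\,d\mu(q),\qquad T_*g=\sup_{\varepsilon>0}|T_\varepsilon g|.$$
A kernel is *bounded on $\Gamma$* if its truncations $T_\varepsilon$ are uniformly bounded on $L^2(\mu)$. It is a *CZ kernel for $\Gamma$* if $T_*$ is bounded on $L^p(\mu)$ for all $1<p<\infty$.

### 1.2. Previous results

- In $\mathbb R^n$, David [D] proved boundedness on regular curves. David and Semmes [DS] proved that a regular set is UR exactly when all odd kernels in $\mathcal K^\infty$ are bounded on it. For general odd kernels, the weakest smoothness hypothesis I know of is Tolsa's scale-invariant $C^2$ condition [T].
- Fässler and Orponen [FO] proved that $k\in\mathcal K^\infty$ is a CZ kernel for regular curves in $\mathbb H^1$ if $k(-z,-t)=-k(z,t)$ or $k(-z,t)=-k(z,t)$. Their Question 1 asks whether this holds for every smooth $(-1)$-homogeneous kernel that is uniformly bounded on horizontal lines.
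- Chousionis, Li and Zimmerman [CLZi2] proved that, in any Carnot group, uniform boundedness on horizontal lines implies boundedness on compact $C^{1,\alpha}$ regular curves. On general regular curves they treated particular nonnegative kernels [CLZi1].
- The Chousionis–Li kernels $K_\alpha=|t|^{\alpha/2}/\|(z,t)\|^{\alpha+1}$ on $\mathbb H^1$ [CL], with the Korányi norm, are bounded on all regular curves if $\alpha\ge4$ [FO]. Zhang [Zh] showed that this fails for $\alpha<4$. Chousionis, Li and Zhang [CLZh] showed that a $1$-regular set on which $K_4$ is bounded lies in a regular curve.

For the geometry of low-dimensional UR sets in $\mathbb H^n$, see [FPZ, CFZ].

### 1.3. New results

Call $k$ **admissible** if
$$k^-\in\mathcal K^{0,1},\qquad k^+\in\mathcal K^{1,1},\qquad k^+=0\ \text{ on }V_1\setminus\{0\}.$$
The odd and horizontally odd kernels of [FO] are admissible, and so is $K_\alpha$ for $\alpha\geq4$.

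**Theorem A.** *Let $\Gamma$ be an $m$-regular set in a Carnot group. The following are equivalent.*

*(a) $\Gamma$ is uniformly rectifiable.*

*(b) Every admissible kernel is a CZ kernel for $\Gamma$.*

*(c) Every admissible kernel in $\mathcal K^\infty$ is bounded on $\Gamma$.*

**Theorem B.** *Suppose that $m=1$ and $G$ is any Carnot group, or that $G=\mathbb H^n$ and $1\le m\le n$. Let $k$ be $(-m)$-homogeneous, with $k^-\in\mathcal K^{0,1}$ and $k^+\in\mathcal K^{1,1}$. The following are equivalent.*

*(a) $k$ is a CZ kernel for every $m$-dimensional UR set.*

*(b) $k$ is bounded on every horizontal $m$-plane.*

*(c) $k$ has mean zero on the Euclidean unit sphere of every horizontal $m$-plane.*

The case $m=1$ answers [FO, Question 1] affirmatively, in every Carnot group. For $m=n\ge2$, Theorem B also covers kernels that are not admissible, such as the even kernel $(|z_1|^2-|z_2|^2)/\|(z,t)\|^{n+2}$ with the Korányi norm. Indeed, every horizontal $n$-plane is a unitary image of $\mathbb R^n$, so each $|z_i|^2$ has mean $1/n$ on its unit sphere.

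In these theorems $C^{1,1}$ cannot be replaced by $C^{1,\beta}$ with $\beta<1$, by Zhang's result for $K_{2+2\beta}$. The Lipschitz hypothesis, and the homogeneity in Theorem B, are also needed.

**Theorem C.** *Let $m=1$ and let $G=\mathbb R^2$ or $\mathbb H^1$. There is a regular curve $\Gamma$, namely a Lipschitz graph or its horizontal lift, with the following properties.*

*(i) Let $\varpi$ be a concave modulus of continuity with $\varpi(t)/t\to\infty$ as $t\to0$. There is an odd kernel, unbounded on $\Gamma$, whose rescalings $k_r$ are uniformly bounded and have a common modulus of continuity $O(\varpi)$ on each compact subset of $G\setminus\{0\}$.*

*(ii) Some $k\in\mathcal K^\infty$ is uniformly bounded on horizontal lines but unbounded on $\Gamma$.*

The implication (a)⇒(b) of Theorem A improves the main theorem of [FO] in the group, the dimension, the symmetry and the smoothness. In $\mathbb R^n$ it lowers the $C^2$ hypothesis of [T] to the optimal Lipschitz condition. The results concern sets modelled on $\mathbb R^m$, and do not address intrinsic graphs of codimension one.

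Linearising at each scale and applying the $T1$ theorem goes back to Christ [Ch] and Hofmann [H], and is also used in [FO]. We apply it directly to the endpoint map of horizontal curves, which avoids commutator expansions and corona decompositions. Lipschitz maps into $G$ need not extend when $m\geq2$, so we extend only the horizontal projection and estimate the resulting error.

### 1.4. Results used without proof

A kernel $K(x,y)$ on a metric space is *standard* if $|K(x,y)|\lesssim d(x,y)^{-m}$ and
$$|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\lesssim \frac{d(x,x')}{d(x,y)^{m+1}}\quad\text{when }d(x,x')\le \tfrac12d(x,y).$$
If $k\in\mathcal K^{0,1}$, then $k(p^{-1}q)$ is standard. To see this, normalise to $p=0$ and $\|q\|=1$, and use (1) and the smoothness of the group law.

**(Q1)** [DJ] A symmetric or antisymmetric standard kernel on $\mathbb R^m$ is bounded if, for all balls $B$ of radius $r>\varepsilon>0$,
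$$\int_B\Big|\int_{\varepsilon<|x-y|<r}K(x,y)\,dy\Big|\,dx\lesssim r^m.$$
This is the $T1$ theorem applied to smooth truncations of $K$; compare [FO, §2.2]. The part of $T1$ coming from $|x-y|\ge r$ has oscillation $O(1)$ on $B$, so $T1\in\mathrm{BMO}$. For a bump $\phi$ adapted to $B$ we have $T\phi(x)=\phi(x)\int_{|x-y|<r}K(x,y)\,dy+O(1)$ on $B$, which gives weak boundedness.

**(Q2)** [NTV, Theorem 1.1] Let $\nu$ be a measure on a separable metric space with $\nu(B(x,r))\lesssim r^m$. If a standard kernel is bounded on $L^2(\nu)$, then $T_*$ is bounded on $L^p(\nu)$ for $1<p<\infty$, with quantitative bounds.

**(Q3)** [S, Corollary 1.2] If $\Gamma$ is UR then, after changing the constants, the maps in (2) can be taken $L$-bi-Lipschitz. Passing to the closure, we may take $E$ compact.

**(Q4)** [BHS, Theorem A] Call $(p,t)\in\Gamma\times(0,\operatorname{diam}\Gamma)$ *$\varepsilon$-flat* if $\Gamma\cap B(p,t)$ is within Gromov–Hausdorff distance $\varepsilon t$ of a ball of radius $t$ in some $m$-dimensional normed space. An $m$-regular space $\Gamma$ is UR if, for every $\varepsilon>0$, the restriction of $d\mu(p)\,dt/t$ to the pairs that are not $\varepsilon$-flat is a Carleson measure.

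**(Q5)** [WY] If $m\le n$, every $L$-Lipschitz map from a subset of $\mathbb R^m$ to $\mathbb H^n$ has a $CL$-Lipschitz extension to $\mathbb R^m$.

## 2. The endpoint map

A *path* is a Lipschitz map $\gamma:[0,1]\to V_1$ with $\gamma(0)=0$. Let $\mathcal E(\gamma)\in G$ be the endpoint of its horizontal lift starting at $0$. Then $\pi\mathcal E(\gamma)=\gamma(1)$ and $\mathcal E(t\mapsto tv)=v$. Reversing a path changes the sign of $\mathcal E$.

Write $\Delta_Ju=u(b)-u(a)$ for $J=[a,b]$, and define
$$[u]^2=\sum_{J\subset[0,1]\text{ dyadic}}|J|^{-1/2}|\Delta_Ju|^2.$$

**Lemma 1.** *There are finitely many polynomial maps $\Lambda_l:V_1\to\operatorname{Hom}(V_1,\mathfrak g)$ such that the following hold for $M$-Lipschitz paths, with constants depending on $M$ and $G$.*

*(a) $|\mathcal E(\gamma)-\mathcal E(\tilde\gamma)|\lesssim\|\gamma-\tilde\gamma\|_\infty\lesssim[\gamma-\tilde\gamma]$.*

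*(b) If $v=\gamma(1)$ and $u(t)=\gamma(t)-tv$, then*
$$\mathcal E(\gamma)=v+\sum_l\Lambda_l(v)\int_0^1t^lu(t)\,dt+O([u]^2).$$

*Proof.* By Birkhoff's embedding theorem, we may regard $\mathfrak g$ as a Lie algebra of strictly upper triangular matrices. The matrix exponential and logarithm are then polynomial. Solving $S'=S\gamma'$ with $S(0)=I$ gives the finite sum
$$e^{\mathcal E(\gamma)}=I+\sum_{j\ge1}\int_{0<t_1<\dots<t_j<1}\gamma'(t_1)\cdots\gamma'(t_j)\,dt.\tag{3}$$

Let $u$ be any path. Up to a null set, an interval $J\subset[0,1]$ is a disjoint union of dyadic intervals $J_i$, with at most two of each length. By Cauchy–Schwarz, $\sum_i|\Delta_{J_i}u|\lesssim[u]$. In particular $\|u\|_\infty\lesssim[u]$.

Put $D(J)=\iint_{t<t';\ t,t'\in J}u'(t)u'(t')\,dt\,dt'$. The triangle defining $D(J_i)$ is tiled by the squares $J'_-\times J'_+$, where $J'_\pm$ are the halves of a dyadic interval $J'\subset J_i$. Hence $|D(J_i)|\lesssim\sum_{J'\subset J_i}|\Delta_{J'}u|^2$, and
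$$|D(J)|\lesssim\sum_i|D(J_i)|+\Big(\sum_i|\Delta_{J_i}u|\Big)^2\lesssim[u]^2.\tag{4}$$

For (a), telescope the difference of the expressions (3). Each term has one factor $(\gamma-\tilde\gamma)'(t_i)$. Integrating first in $t_i$ bounds the term by $C\|\gamma-\tilde\gamma\|_\infty$.

For (b), substitute $\gamma'=v+u'$ in (3). The terms without $u'$ sum to $e^v$. A term with exactly one $u'$ has the form $\int_0^1P(t)v^au'(t)v^b\,dt$, with $P$ a polynomial. Since $u(0)=u(1)=0$, it equals $-\int_0^1P'(t)v^au(t)v^b\,dt$.

In each remaining term, choose two factors $u'$ and integrate first in their variables. If they are not adjacent, this produces two increments of $u$. If they are adjacent, it produces some $D(J)$. In both cases the term is $O([u]^2)$, using (4) in the second.

Finally, Taylor expand the logarithm at $e^v$ and apply a fixed linear projection onto $\mathfrak g$. ∎

## 3. A model operator on $\mathbb R^m$

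Let $A:\mathbb R^m\to V_1$ be $M$-Lipschitz. For $x\ne y$ write $h=|x-y|$, and set
$$\omega(x,y)=\mathcal E\Big(t\mapsto\frac{A(x+t(y-x))-A(x)}h\Big).$$
Then $\omega(y,x)=-\omega(x,y)$ and $\pi\omega(x,y)=(A(y)-A(x))/h$.

**Proposition 2.** *Let $k^-\in\mathcal K^{0,1}$ and $k^+\in\mathcal K^{1,1}$. Let $\chi\in C_c^\infty(G\setminus\{0\})$ be even, and put $F_h^\pm=\chi k_h^\pm$. Then the kernels*
$$K^-(x,y)=\frac{F^-_h(\omega(x,y))}{h^m},\qquad K^+(x,y)=\frac{F^+_h(\omega(x,y))-F_h^+(\pi\omega(x,y))}{h^m}$$
*are bounded on $L^2(\mathbb R^m)$. The bounds depend on $A$ only through $M$.*

The functions $F_h^\pm$ are uniformly bounded and Lipschitz. Since $k_{h'}=(h'/h)^mk_h\circ\delta_{h'/h}$, we also have $|F^\pm_h-F^\pm_{h'}|\lesssim|h-h'|/h$ for $h'\approx h$. Together with Lemma 1(a), this shows that $K^\pm$ are standard. Moreover $K^-$ is antisymmetric and $K^+$ is symmetric.

We verify the condition in (Q1). The hypotheses are invariant under translation and under the rescaling $A\mapsto A(r\,\cdot)/r$, $k\mapsto k_r$. So we may take $B=B_0:=B(0,1)$. Subtract $A(0)$ from $A$ and multiply by a cutoff equal to $1$ on $B(0,9)$. This does not change the testing integral, and we may now assume
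$$\operatorname{spt}A\subset B(0,10),\qquad \|DA\|_\infty+\|DA\|_2\lesssim1.\tag{5}$$

For a family $g=(g_h)_{h>0}$ of functions on $\mathbb R^m$, put $\|g\|_*^2=\int_0^\infty\|g_h\|_2^2\,dh/h$. Vector-valued families are treated componentwise. We use three terms.

- A family $w$ has *symbol* $\sigma$ if $\widehat{w_h}(\xi)=\sigma(h\xi)|\xi|\widehat A(\xi)$. By Plancherel and (5), it then satisfies $\|w\|_*^2\lesssim\sup_{|e|=1}\int_0^\infty|\sigma(re)|^2\,dr/r$.
- A family $w$ is *oscillating* if it has a symbol with $|\sigma(\zeta)|\lesssim\min(|\zeta|,|\zeta|^{-1})$. Then $\|w\|_*\lesssim1$.
- A family $g$ is *slow* if $g_h=0$ unless $\varepsilon<h<1$, the $g_h$ are uniformly bounded and supported in a fixed ball, and
$$\|g_h(\cdot+hz)-g_h\|_*\lesssim|z|^{1/8}\qquad(z\in\mathbb R^m).$$

**Lemma 3.** *If $g$ is slow, $w$ is oscillating and $|\theta|=1$, then*
$$\int_0^\infty\big(g_h-g_h(\cdot-h\theta)\big)\frac{dh}h\qquad\text{and}\qquad\int_0^\infty g_hw_h\frac{dh}h$$
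*have $L^1(B_0)$ norm $O(1)$, uniformly in $\varepsilon$ and $\theta$.*

*Proof.* Choose a real even Schwartz function $\eta$ with $\widehat\eta$ supported in $\{1/2\le|\xi|\le2\}$ and $\sum_{j\in\mathbb Z}\widehat\eta(2^j\xi)^2=1$ for $\xi\neq0$. Let $Q_r$ be convolution with $r^{-m}\eta(\cdot/r)$. Then $\sum_jQ_{2^jh}^2=I$ on $L^2$ for every $h$. By duality and Plancherel, every family $f$ satisfies
$$\Big\|\int_0^\infty Q_{2^jh}f_h\frac{dh}h\Big\|_2\lesssim\|f\|_*.\tag{6}$$

Since $\int\eta=0$, we have $Q_{2^jh}g_h=\int\eta(z)\big(g_h(\cdot-2^jhz)-g_h\big)dz$. Hence $\|Q_{2^jh}g_h\|_*\lesssim2^{j/8}$. On the Fourier support of $Q_{2^jh}$ we have $|1-e^{-ih\theta\cdot\xi}|\lesssim\min(1,2^{-j})$. By (6), the first function has $L^2$ norm at most
$$C\sum_j\min(1,2^{-j})\,2^{j/8}\lesssim1.$$

For the second function put $w_h^j=Q_{2^jh}w_h$, so that $\|w^j\|_*\lesssim2^{-|j|}$. Then
$$g_hw_h=\sum_jQ_{2^jh}(g_hw_h^j)+\sum_j\int\eta(z)\big(g_h-g_h(\cdot-2^jhz)\big)\,w_h^j(\cdot-2^jhz)\,dz.$$
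Integrate against $dh/h$. By (6), the $j$th term of the first sum has $L^2$ norm $O(2^{-|j|})$. By Cauchy–Schwarz in $(x,h)$, the $j$th term of the second sum has $L^1$ norm $O(2^{j/8}2^{-|j|})$. Both series converge. ∎

Fix a unit vector $\theta$, and put
$$\gamma_{x,h}(t)=\frac{A(x+th\theta)-A(x)}h,\qquad v_{x,h}=\gamma_{x,h}(1),\qquad u_{x,h}(t)=\gamma_{x,h}(t)-tv_{x,h}.$$

**Lemma 4.** *The families $u_{\cdot,h}(t)$ are oscillating, uniformly in $t$ and $\theta$. Moreover*
$$\iint[\gamma_{x+hz,h}-\gamma_{x,h}]^2\,\frac{dx\,dh}h\lesssim|z|^{1/4},\qquad\iint[u_{x,h}]^2\,\frac{dx\,dh}h\lesssim1.\tag{7}$$

*Proof.* Let $J=[a,b]\subset[0,1]$ have length $\ell$. The family $\Delta_J\gamma_{\cdot,h}$ has symbol $\ell\sigma_J$, where
$$\sigma_J(\zeta)=\frac{e^{ib\theta\cdot\zeta}-e^{ia\theta\cdot\zeta}}{\ell|\zeta|}=\frac{i\theta\cdot\zeta}{|\zeta|}+O(|\zeta|),\qquad|\sigma_J(\zeta)|\lesssim\min\Big(1,\frac1{\ell|\zeta|}\Big).$$
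Thus $\Delta_J(\gamma_{\cdot+hz,h}-\gamma_{\cdot,h})$ has symbol $\ell(e^{iz\cdot\zeta}-1)\sigma_J$, and $\Delta_Ju_{\cdot,h}$ has symbol $\ell(\sigma_J-\sigma_{[0,1]})$. These are bounded by
$$C\ell\min(1,\tau|\zeta|)\min\big(1,(\ell|\zeta|)^{-1}\big),\tag{8}$$
with $\tau=|z|$ and $\tau=1$, respectively. Taking $J=[0,t]$ proves the first assertion.

Since $\min(1,\tau r)^2\le(\tau r)^{1/4}$, a family $w$ whose symbol is bounded by (8) satisfies
$$\|w\|_*^2\lesssim\ell^2(\tau/\ell)^{1/4}.\tag{9}$$
Multiply by $\ell^{-1/2}$ and sum over dyadic $J$. Since $\sum_J|J|^{5/4}<\infty$, we obtain (7). ∎

*Proof of Proposition 2.* In polar coordinates, the inner integral in (Q1) is
$$\frac12\int_{S^{m-1}}\int_\varepsilon^1h^m\big(K(x,x+h\theta)+K(x,x-h\theta)\big)\frac{dh}h\,d\theta.$$
It suffices to treat a fixed $\theta$.

For $K^-$, put $g_h(x)=F_h^-(\mathcal E(\gamma_{x,h}))$ for $\varepsilon<h<1$, and $g_h=0$ otherwise. This family is slow by Lemma 1(a) and (7). By antisymmetry, the integrand is $g_h(x)-g_h(x-h\theta)$. So Lemma 3 applies.

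For $K^+$, the functions $F_h^+$ are uniformly $C^{1,1}$. Taylor's formula and Lemma 1 give
$$h^mK^+(x,x+h\theta)=\sum_lDF_h^+(v_{x,h})\Lambda_l(v_{x,h})\int_0^1t^lu_{x,h}(t)\,dt+O([u_{x,h}]^2).$$
The coefficients are uniformly Lipschitz functions of $v_{x,h}$ that vanish near $0$. Restricted to $\varepsilon<h<1$, they are slow by (7). The moments of $u_{x,h}$ are oscillating by Lemma 4. So Lemma 3 handles the sum, and (7) handles the error. The same argument applies to $-\theta$. ∎

## 4. Theorem A: boundedness on UR sets

### 4.1. Bi-Lipschitz pieces

Let $E\subset\mathbb R^m$ be closed and let $f:E\to G$ be $L$-Lipschitz. Let $A:\mathbb R^m\to V_1$ be a $CL$-Lipschitz extension of $\pi\circ f$, and put $\rho=\operatorname{dist}(\cdot,E)$. Constants may depend on $L$.

**Lemma 5.** *For distinct $x,y\in E$ and $h=|x-y|$,*
$$\big|\delta_{1/h}(f(x)^{-1}f(y))-\omega(x,y)\big|\lesssim\frac1h\int_0^1\rho(x+t(y-x))\,dt.$$

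*Proof.* Translate and dilate so that $h=1$ and $f(x)=0$. Let $z_t=x+t(y-x)$ and $\rho_t=\rho(z_t)$, and let $e_t\in E$ be a point nearest to $z_t$. Put
$$p_t=f(e_t)\cdot\big(A(z_t)-A(e_t)\big),$$
and let $q_t$ be the horizontal lift of $t\mapsto A(z_t)$ starting at $0$. Then $\pi p_t=\pi q_t=A(z_t)$.

For $t<t'$, the elements $a=p_t^{-1}p_{t'}$ and $b=q_t^{-1}q_{t'}$ have the same projection. They also satisfy
$$\|a\|+\|b\|\lesssim D:=t'-t+\rho_t+\rho_{t'}.$$
By (1), $|a-b|\lesssim D^2$. Set $w_t=p_tq_t^{-1}$, so that $w_{t'}=p_tab^{-1}q_t^{-1}$. All these points lie in a bounded set and the group law is polynomial. Hence $|w_{t'}-w_t|\lesssim D^2$.

Fix $\kappa>0$, and partition $[0,1]$ by $t_0=0$ and $t_{i+1}=\min\{1,\,t_i+(\rho_{t_i}+\kappa)/2\}$. Since $t\mapsto\rho_t$ is $1$-Lipschitz, each step except the last satisfies
$$D^2\lesssim\int_{t_i}^{t_{i+1}}(\rho_t+\kappa)\,dt.$$
On the last step, $\rho_{t_i}\le1-t_i\le(\rho_{t_i}+\kappa)/2$, so $D\lesssim\kappa$. Sum over the steps and let $\kappa\to0$. Since $w_0=0$, we get $|w_1|\lesssim\int_0^1\rho_t\,dt$. The lemma follows because $f(y)=w_1\cdot\omega(x,y)$. ∎

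**Lemma 6.** *The nonnegative kernel*
$$\mathcal R(x,y)=|x-y|^{-m-1}\int_0^1\rho(x+t(y-x))\,dt$$
*defines a bounded operator on $L^2(E)$, with norm depending only on $m$.*

*Proof.* Let $g_1,g_2\ge0$ vanish off $E$. Polar coordinates and Fubini give
$$\iint\mathcal R(x,y)g_1(x)g_2(y)\,dx\,dy=\int_{S^{m-1}}\int_{\mathbb R^m}\rho(z)\int_0^\infty\!\!\int_0^\infty\frac{g_1(z-a\theta)g_2(z+b\theta)}{(a+b)^3}\,da\,db\,dz\,d\theta.$$
Only $a,b\ge\rho(z)$ contribute, and $(a+b)^3\ge a^{3/2}b^{3/2}$. Let $M_\theta$ be the one-dimensional maximal operator in direction $\theta$. For $\rho(z)>0$,
$$\int_{\rho(z)}^\infty g_i(z\pm a\theta)\,a^{-3/2}\,da\lesssim\rho(z)^{-1/2}M_\theta g_i(z).$$
So the whole integral is at most $C\iint M_\theta g_1\,M_\theta g_2\,dz\,d\theta\lesssim\|g_1\|_2\|g_2\|_2$. ∎

Now suppose that $f$ is $L$-bi-Lipschitz. In Proposition 2, choose $\chi=1$ on $\{\lambda^{-1}\le\|p\|\le\lambda\}$ for some $\lambda\ge L$. For $x,y\in E$,
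$$k(f(x)^{-1}f(y))=h^{-m}(F_h^-+F_h^+)\big(\delta_{1/h}(f(x)^{-1}f(y))\big).$$
Lemma 5 therefore gives
$$k(f(x)^{-1}f(y))=K^-+K^++K^0+O(\mathcal R),\qquad K^0(x,y)=h^{-m}F_h^+\Big(\frac{A(y)-A(x)}h\Big).\tag{10}$$

If $k$ is admissible, then $K^0=0$. By Proposition 2 and Lemma 6, the kernel in (10) is bounded on $L^2(E)$. The measure $\mathcal H^m|_{f(E)}$ is comparable to the image of Lebesgue measure on $E$. Truncating by $|x-y|$ or by $d(f(x),f(y))$ changes the operator by at most a constant times the maximal function. Thus **an admissible kernel is bounded on $L^2(\mathcal H^m|_{f(E)})$, with a bound depending on $E$ and $f$ only through $L$.**

### 4.2. From big pieces to the whole set

By (Q3), the next lemma completes the proof of (a)⇒(b). It is David's good-$\lambda$ method [D]; see also [FO, Zi]. We include a proof because our pieces need not be regular sets.

**Lemma 7.** *Let $K$ be a standard kernel on an $m$-regular set $\Gamma$. Suppose every ball of $\Gamma$ of radius $r\le\operatorname{diam}\Gamma$ contains a compact set $F$ with $\mu(F)\gtrsim r^m$ such that $K$ is bounded on $L^2(\mu|_F)$, with uniform constants. Then $T_*$ is bounded on $L^p(\mu)$ for $1<p<\infty$.*

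*Proof.* Let $\mathcal M$ be the uncentred maximal operator of $\mu$. Use the truncations $K_\varepsilon(x,y)=K(x,y)\phi(d(x,y)/\varepsilon)$, where $\phi$ is Lipschitz, $\phi=0$ on $[0,1]$ and $\phi=1$ on $[2,\infty)$. They are uniformly standard, and they change $T_*g$ by $O(\mathcal Mg)$. Restrict the supremum to $\varepsilon\ge\varepsilon_0$, and take $g$ bounded with bounded support. Then $T_*g$ is lower semicontinuous, lies in $L^p$, and tends to $0$ at infinity. Our bounds will not depend on $\varepsilon_0$. Fix $1<q<p$.

*A local estimate.* Let $B$ and $F$ be as in the hypothesis, and let $g$ be supported in $10B$. We claim that
$$T_*g\lesssim r^{-m/q}\|g\|_q\quad\text{on a subset of $B$ of measure}\gtrsim r^m.\tag{11}$$
Let $F'$ be the closed set of $x\in F$ such that $\mu(F\cap B(x,t))\ge\kappa t^m$ for all $0<t\le20r$. The $5r$-covering theorem gives $\mu(F\setminus F')\lesssim\kappa r^m$. Fix $\kappa$ so small that $\mu(F')\gtrsim r^m$.

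For $y\in10B\setminus F'$ put
$$t_y=d(y,F'),\qquad F_y=F\cap B(y,2t_y),\qquad b_y=\mathbf 1_{F_y}/\mu(F_y).$$
Then $\mu(F_y)\approx t_y^m$. The function
$$\tilde g=g\mathbf 1_{F'}+\int_{10B\setminus F'}b_y\,g(y)\,d\mu(y)$$
is supported in $F$. It satisfies $\|\tilde g\|_q\lesssim\|g\|_q$, by duality and the bound $|\int b_y\psi\,d\mu|\lesssim\mathcal M\psi(y)$. Moreover,
$$\int_{F'}\sup_\varepsilon|K_\varepsilon(x,y)-T_\varepsilon b_y(x)|\,d\mu(x)\lesssim1.$$
Indeed, where $d(x,y)>4t_y$ the integrand is $O(t_y\,d(x,y)^{-m-1})$. On the rest of $F'$, use $|K_\varepsilon(x,y)|\lesssim t_y^{-m}$, Cauchy–Schwarz, and (Q2) for $\mu|_F$.

Using (Q2) once more,
$$\int_{F'}T_*g\,d\mu\le\int_{F'}T_*\tilde g\,d\mu+C\|g\|_1\lesssim r^{m-m/q}\|g\|_q.$$
Chebyshev's inequality gives (11).

*The good-$\lambda$ inequality.* Put $\mathcal Ng=(\mathcal M|g|^q)^{1/q}$ and $U=\{T_*g>\lambda\}$, and let $\beta>0$ be small. Suppose first that $U\ne\Gamma$. Choose disjoint balls $B_i=B(x_i,\frac12d(x_i,\Gamma\setminus U))\subset U$ such that the balls $5B_i$ cover $U$.

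Suppose $B_i$ contains a point where $\mathcal Ng\le\beta\lambda$. Comparison with a point of $3B_i\setminus U$, using the standard kernel estimates, gives
$$T_*(g\mathbf 1_{\Gamma\setminus10B_i})\le\lambda+C\beta\lambda\quad\text{on }B_i.$$
By (11), $T_*(g\mathbf 1_{10B_i})\le C\beta\lambda$ on a fixed proportion of $B_i$. Summing over $i$ gives
$$\mu\{T_*g>(1+2C\beta)\lambda,\ \mathcal Ng\le\beta\lambda\}\le(1-c)\mu(U),$$
with $c,C>0$ independent of $\beta$. If $U=\Gamma$, then $\Gamma$ is bounded, and the same inequality follows from (11) with $B=\Gamma$.

Integrating in $\lambda$,
$$(1+2C\beta)^{-p}\|T_*g\|_p^p\le(1-c)\|T_*g\|_p^p+\beta^{-p}\|\mathcal Ng\|_p^p.$$
For small $\beta$ this gives $\|T_*g\|_p\lesssim\|g\|_p$. Let $\varepsilon_0\to0$ and use density. ∎

## 5. Theorem A: the converse

The implication (b)⇒(c) is trivial. For (c)⇒(a), we adapt the random sign and local symmetry argument of David and Semmes [DS], and then apply (Q4).

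Let $\Psi$ be the space of $\psi\in C_c^\infty(G\setminus\{0\})$ whose restriction to $V_1$ is odd. For $\psi\in\Psi$ put
$$S_j^\psi g(p)=2^{-jm}\int\psi\big(\delta_{2^{-j}}(p^{-1}q)\big)g(q)\,d\mu(q).$$
For every $c\in\ell^\infty(\mathbb Z)$, the kernel $\sum_jc_j2^{-jm}\psi\circ\delta_{2^{-j}}$ is admissible and lies in $\mathcal K^\infty$. Apply Banach–Steinhaus to the functionals $c\mapsto\langle T_\varepsilon g,g'\rangle$, where $g,g'$ have bounded support and unit $L^2$ norm. By hypothesis (c), the operator norms are $O(\|c\|_\infty)$.

Averaging over finite sequences of signs gives $\sum_j\|S_j^\psi g\|_2^2\lesssim_\psi\|g\|_2^2$. For a ball $B$ of radius $r$, take $g=\mathbf 1_{CB}$ with $C=C(\psi)$ large. We obtain
$$\sum_{2^j\le r}\int_B|S_j^\psi1|^2\,d\mu\lesssim_\psi r^m.$$

Choose $\psi_1,\psi_2,\ldots\in\Psi$ such that each $\psi\in\Psi$ is a uniform limit of members of this sequence supported in a common compact set. Put
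$$\alpha_N(p,j)=2^{-jm}\sum_{i\le N}\int_{B(p,N2^j)}|S_j^{\psi_i}1|^2\,d\mu.$$
Call $(p,t)$, where $2^j\le t<2^{j+1}$, *$N$-good* if $\alpha_N(p,j)\le1/N$ and $t\le\operatorname{diam}(\Gamma)/N$. By Fubini and Chebyshev, the restriction of $d\mu\,dt/t$ to the remaining pairs is a Carleson measure. By (Q4), it suffices to show that for each $\varepsilon>0$ there is $N$ such that every $N$-good pair is $\varepsilon$-flat.

Suppose instead that for every $N$ some $N$-good pair $(p_N,t_N)$ is not $\varepsilon$-flat. Let $\Gamma_N=\delta_{2^{-j_N}}(p_N^{-1}\Gamma)$. These sets are uniformly regular, and their diameters tend to infinity. Along a subsequence, $\mathcal H^m|_{\Gamma_N}$ converges weakly to a measure $\nu$, and $\Gamma_N$ converges locally in the Hausdorff sense to $\Sigma=\operatorname{spt}\nu\ni0$. Also $\nu(B(q,r))\approx r^m$ for all $q\in\Sigma$ and $r>0$.

The functions $q\mapsto\int_{\Gamma_N}\psi_i(q^{-1}q')\,d\mathcal H^m(q')$ converge locally uniformly. Since $\alpha_N(p_N,j_N)\to0$, we conclude that
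$$\int\psi(q^{-1}q')\,d\nu(q')=0\qquad(q\in\Sigma,\ \psi\in\Psi).$$

The space $\Psi$ contains all nonnegative bumps supported off $V_1$. Hence $q^{-1}\Sigma\subset V_1$ for every $q\in\Sigma$, and in particular $\Sigma\subset V_1$. For $q,q'\in\Sigma$, the second layer of $q^{-1}q'$ is $-\frac12[q,q']$, so $[q,q']=0$. Thus $\Sigma$ spans an abelian subspace $W\subset V_1$. On $W$, the group law is addition and $d$ is given by a norm.

The space $\Psi$ also contains all odd test functions supported away from $0$. Hence $\Sigma=2q-\Sigma$ for every $q\in\Sigma$. Composing with the reflection in $0$, we see that the closed subgroup $H=\{w\in W:\Sigma+w=\Sigma\}$ satisfies
$$2\Sigma\subset H\subset\Sigma.$$
So $H$ has Hausdorff dimension $m$, and its identity component is an $m$-dimensional subspace $W_0$.

If $H\ne W_0$, then $\Sigma\cap B(0,R)$ contains $\gtrsim R^{m+1}$ uniformly separated points for large $R$. This contradicts the regularity of $\nu$. Hence $H=W_0$, and so $\Sigma=W_0$.

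Therefore $\Gamma_N\cap B(0,t)$ converges to the normed ball $W_0\cap B(0,t)$ in Hausdorff distance, uniformly for $1\le t\le2$. This contradicts the choice of $(p_N,t_N)$ and proves Theorem A. ∎

## 6. Proof of Theorem B

Horizontal planes are UR, so (a)⇒(b). On a horizontal plane $W$ with unit sphere $S_W$, the operator is a Euclidean convolution. Near $0$,
$$T_\varepsilon\mathbf 1_{B(0,1)}=c_W\log(1/\varepsilon)\int_{S_W}k+O(1),\qquad c_W>0.$$
This gives (b)⇒(c). If $m=1$, condition (c) says that $k$ is admissible, and Theorem A gives (a).

It remains to prove (c)⇒(a) for $G=\mathbb H^n$ and $2\le m\le n$. Let $f:E\to G$ be $L$-bi-Lipschitz. By Section 4, it suffices to bound the kernel $K^0$ of (10) on $L^2(E)$, for an extension $A$ and a number $\lambda=\lambda(L)$ of our choice. By homogeneity, $F:=F_h^+|_{V_1}$ does not depend on $h$.

Extend $f$ by (Q5) and put $A=\pi\circ f$. We keep the notation $\rho=\operatorname{dist}(\cdot,E)$ for the original set $E$. Let $\Omega(v,w)=v^TJw$ be the symplectic form on $V_1=\mathbb R^{2n}$, where $J^T=-J$ and $J^2=-I$. The last coordinate of $f$ is locally Lipschitz, with differential $\frac12\Omega(A,dA)$. Differentiating in the sense of distributions gives
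$$\Omega(\partial_iA,\partial_jA)=0\quad\text{a.e.}\tag{12}$$

Fix an even, nonnegative $\varphi\in C_c^\infty(B_0)$ of integral $1$, and let $\varphi_h=h^{-m}\varphi(\cdot/h)$. For linear maps $P:\mathbb R^m\to V_1$, let $\Phi(P)$ be the mean of $F(P\theta)$ over $\theta\in S^{m-1}$. This is a bounded $C^{1,1}$ function. Set
$$P_{z,h}=(\varphi_h*DA)(z),\qquad K^1(x,y)=h^{-m}\Phi(P_{(x+y)/2,h}),\quad h=|x-y|.$$

**Step 1: $K^0-K^1$ is bounded on $L^2(\mathbb R^m)$.** This kernel is symmetric and standard. We verify (Q1), normalising as in (5). The function $F(P_{x,h}\theta)-\Phi(P_{x,h})$ has mean zero in $\theta$. In the testing integral we may therefore replace $h^m(K^0-K^1)(x,x+h\theta)$ by
$$\big[F(v_{x,h})-F(P_{x,h}\theta)\big]-\big[\Phi(P_{x+h\theta/2,h})-\Phi(P_{x,h})\big].$$
The increments $v_{x,h}-P_{x,h}\theta$ and $P_{x+h\theta/2,h}-P_{x,h}$ have symbols
$$\sigma_{[0,1]}(\zeta)-\widehat\varphi(\zeta)\frac{i\theta\cdot\zeta}{|\zeta|}\qquad\text{and}\qquad(e^{i\theta\cdot\zeta/2}-1)\,\widehat\varphi(\zeta)\frac{i\zeta}{|\zeta|},$$
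so they are oscillating. The symbol of $P_{x+hz,h}-P_{x,h}$ obeys (8) with $\ell=1$ and $\tau=|z|$. By (9), the families $DF(P_{x,h}\theta)$ and $D\Phi(P_{x,h})$, restricted to $\varepsilon<h<1$, are slow.

By Taylor's formula, each bracket has the form $g_hw_h+O(|w_h|^2)$, with $g$ slow and $w$ oscillating. Lemma 3 and the bound $\|w\|_*\lesssim1$ complete this step.

**Step 2: a pointwise bound.** Define
$$b(z,h)=\inf_P\,h^{-m-1}\iint_{B(z,2h)^2}\frac{|A(x)-A(y)-P(x-y)|^2}{|x-y|^{m+1}}\,dx\,dy,$$
$$c(z,h)=b(z,h)+h^{-m-1}\int_{B(z,2h)}\rho.$$
We claim that, if $\lambda$ is large enough,
$$|\Phi(P_{z,h})|\lesssim c(z,h).\tag{13}$$

Normalise to $z=0$ and $h=1$, and write $P=P_{0,1}$. Since $\Phi$ is bounded, we may assume $c\le c_0$ for a small constant $c_0=c_0(L)$.

Let $P'$ attain the infimum defining $b$. After subtracting its mean, $A-P'$ has $H^{1/2}(B(0,2))$ norm $O(b^{1/2})$. Integration by parts against $\varphi$ gives $|P-P'|\lesssim b^{1/2}$. Hence $u=A-P-\mathrm{const}$, with a suitable constant, satisfies
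$$\|u\|^2_{H^{1/2}(B(0,2))}\lesssim b,\qquad\int\varphi\,Du=0.$$
Integrate (12) against $\varphi$. The terms linear in $u$ vanish, and integration by parts gives
$$\Omega(Pe_i,Pe_j)=-\int\varphi\,\Omega(\partial_iu,\partial_ju)=\frac12\int\big(\partial_i\varphi\,\Omega(u,\partial_ju)-\partial_j\varphi\,\Omega(u,\partial_iu)\big).$$
Cut off $u$ and use the duality of $H^{1/2}$ and $H^{-1/2}$. This shows that $|P^TJP|\lesssim b$.

Next we show that $P$ is uniformly injective. The functions $u$ and $\rho$ are uniformly Lipschitz and small in $L^1(B(0,2))$. So they are uniformly $o(1)$ on $B_0$ as $c_0\to0$. For a unit vector $\theta$, the points $0$ and $\theta$ are then within $o(1)$ of $E$, and
$$d(f(0),f(\theta))\ge L^{-1}-o(1).$$
On the other hand, Lemma 5 applied to the extended map, together with Lemma 1(a), gives
$$f(0)^{-1}f(\theta)=\omega(0,\theta)=P\theta+o(1).$$
Thus $(2L)^{-1}\le\|P\theta\|\le CL$ if $c_0$ is small.

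The map $P\mapsto P^TJP$, with values in the antisymmetric matrices, is a submersion at every injective $P$. Indeed, for antisymmetric $Y$, its derivative in the direction $JP(P^TP)^{-1}Y$ is $-2Y$. By the implicit function theorem and compactness, there is $\tilde P$ with
$$\tilde P^TJ\tilde P=0,\qquad|P-\tilde P|\lesssim b.$$
For $c_0$ small and $\lambda=\lambda(L)$ large, $\lambda^{-1}\le\|\tilde P\theta\|\le\lambda$ for every unit $\theta$. So $\chi(\tilde P\theta)=1$, and $W=\tilde P\mathbb R^m$ is a horizontal $m$-plane. By homogeneity and a linear change of variables,
$$\int_{S^{m-1}}k^+(\tilde P\theta)\,d\theta=\det(\tilde P^T\tilde P)^{-1/2}\int_{S_W}k=0.$$
Therefore $\Phi(\tilde P)=0$. Since $\Phi$ is Lipschitz, (13) follows.

**Step 3: $|K^1|$ is bounded on $L^2(E)$.** We first check that
$$c(z,h)\,\mathbf 1_{\{\rho(z)\le h\}}\,\frac{dz\,dh}h\tag{14}$$
is a Carleson measure. By scaling, it suffices to integrate over $B_0\times(0,1)$.

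For the term $b$, localise as in (5), choose $P=P_{z,h}$, and substitute $x=z+hx'$ and $y=z+hy'$. The family
$$\frac{A(z+hx')-A(z+hy')}h-P_{z,h}(x'-y')$$
has a symbol obeying (8), with $\ell=|x'-y'|\le4$ and $\tau=1$. By (9),
$$\iint b\,\frac{dz\,dh}h\lesssim\iint_{B(0,2)^2}|x'-y'|^{7/4-m-1}\,dx'\,dy'<\infty.$$
For the other term, $\rho(z)\le h$ implies $\rho\le3h$ on $B(z,2h)$. By Fubini, its integral is at most
$$C\int_{B(0,3)\setminus E}\rho(x)\int_{\rho(x)/3}^\infty h^{-2}\,dh\,dx\lesssim1.$$

Now let $x,y\in E$. If $|z-x|\le|x-y|$ and $2|x-y|\le h\le4|x-y|$, then $x,y\in B(z,h)$, $\rho(z)\le h$, and
$$c\big(\tfrac{x+y}2,|x-y|\big)\lesssim c(z,h).$$
Use (13) and average over these $(z,h)$. For $g_1,g_2\ge0$ supported in $E$, this gives
$$\iint|K^1(x,y)|\,g_1(x)g_2(y)\,dx\,dy\lesssim\iint_{\rho(z)\le h}\ \prod_{i=1}^2\Big(h^{-m}\int_{B(z,h)}g_i\Big)\,c(z,h)\frac{dz\,dh}h.$$
By Cauchy–Schwarz and Carleson's embedding theorem for (14), the right side is $O(\|g_1\|_2\|g_2\|_2)$.

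Steps 1 and 3 show that $K^0$ is bounded on $L^2(E)$. This proves Theorem B. ∎

## 7. Proof of Theorem C

We work first in $\mathbb R^2$. As in [Zh], the slope of the graph is built from Rademacher functions at widely separated scales.

**The graphs.** Let $\mathrm{sq}$ be the $1$-periodic function equal to $1$ on $[0,\frac12)$ and $-1$ on $[\frac12,1)$. Fix a large integer $N$, put $\epsilon=N^{-1/2}$, and let $R$ be an even integer, sufficiently large in terms of $N$. Define
$$S_0=0,\qquad S_j(x)=S_{j-1}(x)+\mathrm{sq}(R^jx)\,\mathbf 1_{\{|S_{j-1}(x)|<2\sqrt N\}},\qquad A_N(x)=\epsilon\int_0^xS_N.$$
Then $A_N$ is $3$-Lipschitz and $A_N(0)=A_N(1)=0$. The function $S_j$ is integer valued and constant on the intervals of the grid $\frac12R^{-j}\mathbb Z$. Also $|\int_0^x(S_N-S_j)|\le R^{-j-1}$.

Let $X$ be the set of $x\in[0,1]$ such that
$$|S_j(x)|<2\sqrt N\quad\text{and}\quad\operatorname{dist}\big(x,\tfrac12R^{-j}\mathbb Z\big)>R^{-j-1/4}\qquad(0\le j\le N).$$
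The signs $\mathrm{sq}(R^jx)$ are independent on $[0,1]$. Kolmogorov's inequality gives $|X|\ge\frac34-4(N+1)R^{-1/4}\ge\frac23$.

Put $D(x,s)=(A_N(x+s)-A_N(x))/(\epsilon s)$. For $x\in X$ and $1\le j\le N$,
$$D(x,s)=S_{j-1}(x)+\frac1s\int_x^{x+s}\mathrm{sq}(R^jt)\,dt+O(R^{-1})\qquad\text{if }\tfrac18R^{-j}\le|s|\le R^{-j},\tag{15}$$
$$D(x,s)=S_j(x)+O(R^{-1/2})\qquad\text{if }R^{-j-1/2}\le|s|\le R^{-j-1/4}.\tag{16}$$
In both ranges $x+s\in[0,1]$. Fix an even $\zeta\in C_c^\infty(-4,4)$ equal to $1$ on $[-3,3]$. For a kernel $k$, write
$$\mathcal Ik(x)=\int k\big(s,A_N(x+s)-A_N(x)\big)\,ds.$$

**Kernels for (i).** Let $\phi\ge0$ be a nonzero smooth bump supported very near $1/4$. Put
$$k^{(N)}(s,y)=\frac{\varpi(\epsilon)}s\sum_{j=1}^N\phi(R^j|s|)\,\zeta(y/s)\sin\frac{2\pi y}{\epsilon s},$$
extended by zero where $s=0$. This kernel is odd. On compact subsets of $\mathbb R^2\setminus\{0\}$, its rescalings have size $O(\varpi(\epsilon))$ and Lipschitz constant $O(\varpi(\epsilon)/\epsilon)$. Since $\varpi(\epsilon)\min(1,t/\epsilon)\le\varpi(t)$, the $k^{(N)}$ form a bounded set in the Fréchet space $\mathcal X_1$ of odd kernels with the regularity in (i).

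By (15), for $x\in X$,
$$\mathcal Ik^{(N)}(x)=\varpi(\epsilon)\Big(\sum_{j=1}^NW(R^jx)+O(N/R)\Big),\qquad W(x)=\int\phi(|s|)\sin\Big(\frac{2\pi}s\int_x^{x+s}\mathrm{sq}\Big)\frac{ds}s.$$
The function $W$ is continuous and $1$-periodic. It has mean zero because $W(x+\frac12)=-W(x)$. It is not identically zero: at $x=3/32$, the sine vanishes for $s$ near $1/4$ and equals $-1$ at $s=-1/4$.

As $R\to\infty$, the distribution of $(Rx,\dots,R^Nx)$ modulo $1$ tends to the uniform distribution on the torus, since each nontrivial Fourier coefficient is eventually zero. By the central limit theorem, there is $c>0$ such that $|\sum_jW(R^jx)|>2c\sqrt N$ on at least half of $[0,1]$, provided $N$ and then $R$ are large. Hence
$$|\mathcal Ik^{(N)}|\ge c\,\varpi(\epsilon)/\epsilon\quad\text{on a subset of $X$ of measure at least }1/6.\tag{17}$$
The choice of $R$ does not depend on $\varpi$.

**Kernels for (ii).** Let $0\le\phi_1\in C_c^\infty(\frac14,\frac12)$ have integral $1$. Put
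$$\tilde k^{(N)}(s,y)=\frac1{|s|\log R}\sum_{j=1}^N(-1)^j\phi_1\Big(\frac{\log(1/|s|)}{\log R}-j\Big)\zeta(y/s)\cos\frac{\pi y}{\epsilon s}.$$
Let $\mathcal X_2$ be the Fréchet space of $k\in\mathcal K^\infty$ with
$$\sup_{|v|=1,\ 0<a<b}\Big|\int_{a<|s|<b}k(sv)\,ds\Big|<\infty.$$
By (Q1), applied to their odd and even parts, its members are uniformly bounded on lines.

Require $\log R\ge e^N$. The derivatives of order $l$ of the rescalings of $\tilde k^{(N)}$ are then $O_l(N^{l/2}e^{-N})$ on compact sets. On a line through $0$ the ratio $y/s$ is constant, so the integrals over consecutive blocks cancel. Thus the $\tilde k^{(N)}$ form a bounded set in $\mathcal X_2$.

For $x\in X$ we have $S_j(x)\equiv j\pmod2$. By (16),
$$\mathcal I\tilde k^{(N)}(x)=2N+O(NR^{-1/2})\qquad(x\in X).\tag{18}$$

**Conclusion.** Let $\Gamma$ be the graph of the $3$-Lipschitz function equal to $2^{-N}A_N(2^Nx-1)$ on $[2^{-N},2^{1-N}]$ for all large $N$, and to $0$ elsewhere.

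Suppose every kernel in $\mathcal X_i$ were bounded on $\Gamma$. By Banach–Steinhaus, applied as in Section 5, the operator norms would be uniformly bounded on bounded subsets of $\mathcal X_i$. The seminorms of $\mathcal X_i$ are invariant under $k\mapsto k_r$. Rescale the $N$th kernel to the $N$th piece of $\Gamma$, and test it on the reciprocal of the arclength density on that piece. As $N\to\infty$, this contradicts (17) for $i=1$ and (18) for $i=2$.

For $\mathbb H^1$, take the horizontal lift of $\Gamma$. It is bi-Lipschitz equivalent to $\Gamma$, and the group differences $(z,t)$ of its points satisfy $|t|\le C|z|^2$. Replace a planar counterexample $k$ by $k(z)\,\zeta\big(t/(C|z|^2)\big)$, extended by zero on the $t$-axis. This preserves regularity and oddness. It also preserves the values of the kernel on horizontal lines and on differences of points of the curve. ∎
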